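\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\symgp}{\mathfrak{S}}
\newcommand{\schur}{\mathsf{s}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{An identity in $\CC[\Sn]$ and the thermodynamic Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

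\begin{document}
\maketitle

\begin{abstract}
In 1971, Gaudin and Takahashi predicted that the free energy of the Heisenberg chain is given by an infinite system of nonlinear integral equations. We prove this at every temperature, together with its analogue for every extreme character of the infinite symmetric group. This covers the $\gl_N$ and $\gl_{N|N'}$ chains in arbitrary fields. The proof rests on an identity in the group algebra of the symmetric group, and involves no Bethe roots. We deduce Sutherland's formula for the ground state energy of the $\gl_N$ antiferromagnet, and the low temperature law predicted by conformal field theory, with central charge $N-1$.
\end{abstract}

\section{Introduction}

Let $\Sn$ be the symmetric group on $\{1,\dots,n\}$, and let
\[
 H_n=\sum_{j=1}^{n-1}\big((j\ \,j{+}1)-1\big)\in\CC[\Sn]\,.
\]
When $\Sn$ permutes the factors of $(\CC^N)^{\otimes n}$, this is the Hamiltonian of the $\gl_N$ Heisenberg chain. If we close the chain by adding $(n\ 1)-1$, it lies in the homogeneous Bethe subalgebra of XXX type, whose eigenspaces correspond to solutions of a discrete inverse Wronskian problem \cite{MTV}. That correspondence accounts for every eigenvalue. It does not say how the exponentially many eigenvalues are distributed when $n$ is large, and this is the question we study.

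Let $x=(x_1,x_2,\dots)$ and $y=(y_1,y_2,\dots)$ be sequences of nonnegative numbers with $\sum x_j+\sum y_j\le1$. Put
\[
 p_1=1\,,\qquad p_k=\sum_j x_j^k+(-1)^{k-1}\sum_j y_j^k\quad(k\ge2)\,.
\]
For a permutation $\sigma$ of a finite set, let $\chi(\sigma)$ be the product of the $p_k$ over its cycle lengths $k$. The functions $\chi$ are the \defn{Thoma characters}, the extreme characters of the infinite symmetric group \cite{Thoma}. On $\Sn$ we have $\chi=\sum_{\lambda\vdash n}\schur_\lambda\chi^\lambda$. Here $\chi^\lambda$ is the character of the irreducible module $M^\lambda$, and $\schur_\lambda\ge0$ is the Schur function evaluated at the power sums $p_k$. For $\beta\in\RR$, define the \defn{partition function} and the \defn{pressure} by
\[
 Z_n=\chi(e^{-\beta H_n})\,,\qquad \phi=\lim_{n\to\infty}\tfrac1n\log Z_n\,.
\]
The free energy per site is $-\phi/\beta$. It is the same for open and closed chains.

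If $y=0$ and $x=(x_1,\dots,x_N)$ has sum $1$, then $Z_n=\tr(g^{\otimes n}e^{-\beta H_n})$ with $g=\diag(x)$. This is the $\gl_N$ chain in an external field, antiferromagnetic for $\beta>0$ and ferromagnetic for $\beta<0$. Nonzero $y$ gives the supersymmetric chains, such as the supersymmetric $t$--$J$ model. If $x=y=0$ and $\beta<0$, then $Z_n$ is the probability that the interchange process on a path is at the identity at time $|\beta|$.

The \defn{thermodynamic Bethe ansatz} is a method for predicting $\phi$. Yang and Yang introduced it for the Bose gas \cite{YY69}, where it was justified in \cite{DLP}. Gaudin \cite{Gaudin} and Takahashi \cite{Takahashi} applied it to the Heisenberg chain. They assumed that Bethe roots arrange themselves in strings, which is not literally true \cite{EKS}. Later derivations use the quantum transfer matrix, and assume instead that certain eigenvalues have no zeros in a strip \cite{KlP,JKS,KNS}. The closest rigorous result we know is due to G\"ohmann, Goomanee, Kozlowski and Suzuki \cite{GGKS}. They justify the quantum transfer matrix method for the spin-$\frac12$ XXZ chain at sufficiently high temperature.

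Our main theorem has no restriction on the temperature, the rank or the fields. Let $Q_{a,s}=\schur_{(s^a)}$ be the Schur function of the rectangle with $a$ rows of length $s$; thus $Q_{a,0}=Q_{0,s}=1$. Let $D=\{(a,s)\mid a,s\ge1,\ Q_{a,s}>0\}$, and put
\[
 \varsigma(u)=\frac1{2\cosh\pi u}\,,\qquad A_s(u)=\frac{s}{u^2+s^2/4}\,.
\]

\begin{theorem}
\label{thm:tba}
Let $\chi$ be a Thoma character, and let $\beta\in\RR$. Set $T_{a,0}=1$ and $T_{0,s}=e^{\beta A_s}$, and set $T_{a,s}=0$ if $Q_{a,s}=0$. There is a unique family of continuous functions $T_{a,s}:\RR\to(0,\infty)$, $(a,s)\in D$, such that $\log(T_{a,s}(u)/Q_{a,s})$ is bounded uniformly in $a,s,u$, and
\begin{equation}
\label{eqn:tba}
 \log T_{a,s}=\varsigma*\log\big(T_{a,s+1}T_{a,s-1}+T_{a+1,s}T_{a-1,s}\big)
\end{equation}
for all $(a,s)\in D$. The pressure is $\phi=\log T_{1,1}(0)$.
\end{theorem}

Here $*$ is convolution on $\RR$. For $\gl_2$, a change of variables gives the equations of Gaudin and Takahashi.

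\begin{corollary}
\label{cor:GT}
Let $\beta\in\RR$, $\theta\ge0$ and $g=\diag(e^\theta,e^{-\theta})$. Set $\eta_0=0$. There is a unique sequence of continuous functions $\eta_s:\RR\to(0,\infty)$, $s\ge1$, with each $\log\eta_s$ bounded, such that
\[
 \log\eta_s=-2\pi\beta\,\delta_{s,1}\,\varsigma+\varsigma*\log\big((1+\eta_{s-1})(1+\eta_{s+1})\big)
\]
and $\frac1s\log\eta_s\to2\theta$ uniformly. We have
\[
 \lim_{n\to\infty}\tfrac1n\log\tr\big(g^{\otimes n}e^{-\beta H_n}\big)=2\beta\log2+\int_\RR\varsigma\log(1+\eta_1)\,du\,.
\]
\end{corollary}

Theorem~\ref{thm:tba} also determines the asymptotics on individual irreducible modules (Corollary~\ref{cor:irreducible}). Since it holds for all $\beta$, we can let the temperature tend to zero.

\begin{theorem}
\label{thm:low}
Let $N\ge2$, and put $e_N=2\int_0^1\frac{1-z^{N-1}}{1-z^N}\,dz$. The least eigenvalue of $H_n$ on $(\CC^N)^{\otimes n}$ is $-e_Nn+o(n)$. Moreover, as $\beta\to+\infty$,
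\[
 \lim_{n\to\infty}\tfrac1n\log\tr_{(\CC^N)^{\otimes n}}e^{-\beta H_n}=\beta e_N+\frac{N(N-1)}{12\,\beta}+o(\beta^{-1})\,.
\]
\end{theorem}

The first statement is Sutherland's formula \cite{Su75}. For $N=2$ it is a theorem \cite{YY66,Kozlowski}, but we know of no earlier proof for $N\ge3$. The second statement is the prediction of conformal field theory \cite{Affleck,BCN}. In that language the correction term is $\pi c/(6v\beta)$, with central charge $c=N-1$ and velocity $v=2\pi/N$. We know of no earlier proof of it even for $N=2$.

Our approach follows the example of Purbhoo \cite{Purbhoo}. In the Gaudin model, he replaced the Bethe ansatz by a single identity in $\CC[\Sn]$, and he asked for analogues in the XXX model. Our identity is not a deformation of his, but we put it to the same use.

An \defn{impurity} is a triple $I=(a,s,u)$, where $a,s\ge0$ are integers, not both zero, and $u\in\CC\setminus\{\pm\frac i2(a+s)\}$. Given $I$, take a set $B$ of $as$ new letters, and define
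\[
 \epsilon_B=\frac1{|B|!}\sum_{\sigma\in\symgp_B}\chi^{(s^a)}(\sigma)\,\sigma\,,\qquad
 K_j(I)=\frac{\sum_{b\in B}(j\ b)-s}{u^2+(a+s)^2/4}\,.
\]
We attach one impurity to each end of the chain, using disjoint sets $B$ and $B'$:
\[
 Z_n(I;I')=\chi\Big(\epsilon_B\,\epsilon_{B'}\,e^{-\beta(H_n+K_1(I)+K_n(I'))}\Big)\,.
\]

\begin{theorem}
\label{thm:main}
For all $a,s\ge1$, $n\ge2$ and $u\in\RR$,
\begin{align*}
 Z_n(a,s,u+\tfrac i2\,;\,a,s,u-\tfrac i2)
 ={}&Z_n(a,s+1,u\,;\,a,s-1,u)\\
 &+Z_n(a+1,s,u\,;\,a-1,s,u)\,.
\end{align*}
In fact this holds with any class function on $\symgp_{n+2as}$ in place of $\chi$.
\end{theorem}

The identity leads to Theorem~\ref{thm:tba} in four steps. As $n\to\infty$ the two ends of the chain become independent, so $Z_n(I;I')/Z_n$ tends to a product $T_{a,s}(u)T_{a',s'}(u')$. The right side of the identity is made of traces of exponentials of self-adjoint elements, so it is positive, and $T_{a,s}$ has no zeros on the lines $\operatorname{Im}u=\pm\frac12$. At $\beta=0$ the function $T_{a,s}$ is a nonzero constant, and no zero can enter the strip between these lines as $\beta$ varies. Hence $\log|T_{a,s}|$ is harmonic in the strip, and \eqref{eqn:tba} is Poisson's formula.

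Several of the ingredients are well known. The bilinear relation behind Theorem~\ref{thm:main} is the $T$-system, and the passage from a zero-free strip to integral equations goes back to Kl\"umper and Pearce \cite{KlP}. Open chains with impurities at the ends were solved by the Bethe ansatz in \cite{Wang}. The idea that impurity partition functions obey fusion relations comes from field theory \cite{BLZ,FLS}. The use of positivity in the group algebra is in the spirit of Karp and Purbhoo \cite{KP}. What we add is the combination of these ideas on a finite open chain, where the absence of zeros can be proved.

Sections~\ref{sec:thoma} and~\ref{sec:yangian} collect what we need about Thoma characters, the equations \eqref{eqn:tba}, and Yangian modules. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and take the limit $n\to\infty$ in Section~\ref{sec:factorization}. Section~\ref{sec:zeros} contains the proofs of Theorem~\ref{thm:tba} and its corollaries, and Section~\ref{sec:low} contains the proof of Theorem~\ref{thm:low}. Some remaining questions are discussed in Section~\ref{sec:discussion}.

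\section{Thoma characters and integral equations}
\label{sec:thoma}

We regard group algebras as $C^*$-algebras, with $\sigma^*=\sigma^{-1}$. A Thoma character is a positive trace with $\chi(1)=1$, and it is multiplicative on elements with disjoint supports.

For any nonzero positive trace $\tau$ and self-adjoint $X,Y$, we have
\begin{equation}
\label{eqn:trace}
 \big|\log\tau(e^{X+Y})-\log\tau(e^X)\big|\le\|Y\|\,,
\end{equation}
because the derivative of $\log\tau(e^{X+tY})$ is $\tau(Ye^{X+tY})/\tau(e^{X+tY})$. In particular, adding or removing one bond changes $\log Z_n$ by at most $2|\beta|$. Thus $|\log Z_{n+m}-\log Z_n-\log Z_m|\le2|\beta|$. It follows that $\phi$ exists, and that
\begin{equation}
\label{eqn:rate}
 \big|\phi-\tfrac1n\log Z_n\big|\le 2|\beta|/n\,.
\end{equation}

We say $\chi$ is of \defn{finite type} if $\sum x_j+\sum y_j=1$ and only finitely many parameters are nonzero. In this case, let $V$ have an orthonormal basis with an even vector for each nonzero $x_j$ and an odd vector for each nonzero $y_j$. Let $g\in\End(V)$ be diagonal, with these parameters as entries. Let $(j\ \,j{+}1)$ act on $V^{\otimes n}$ by exchanging factors $j$ and $j+1$, with a minus sign when both are odd. This is a unitary representation commuting with $g^{\otimes n}$, and
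\[
 \chi(\sigma)=\tr(g^{\otimes n}\sigma)\,.
\]
A permutation supported on an interval acts only on the factors in that interval.

Every Thoma character is a pointwise limit of characters of finite type. To see this, keep the first $m$ terms of $x$ and $y$, and divide the missing mass equally among $m$ new entries of $x$.

The Desnanot--Jacobi identity, applied to the Jacobi--Trudi determinant, gives
\begin{equation}
\label{eqn:Q}
 Q_{a,s}^2=Q_{a,s+1}Q_{a,s-1}+Q_{a+1,s}Q_{a-1,s}\qquad(a,s\ge1)\,.
\end{equation}
Since $\int\varsigma=\frac12$, the constants $Q_{a,s}$ solve \eqref{eqn:tba} when $\beta=0$. We will also need the Fourier transforms
\begin{equation}
\label{eqn:fourier}
 \widehat\varsigma(k)=\frac1{2\cosh(k/2)}\,,\qquad\widehat A_s(k)=2\pi e^{-s|k|/2}\,.
\end{equation}

Uniqueness results for finite systems of this kind can be found in \cite{HR}. For our infinite system we use the following comparison principle.

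\begin{lemma}
\label{lem:comparison}
Let $\Delta\subseteq\{(a,s)\mid a,s\ge1\}$. Let $T$ and $T'$ be families of nonnegative functions which are positive and satisfy \eqref{eqn:tba} for $(a,s)\in\Delta$. Suppose that $T_{a,s}\le T'_{a,s}$ for $(a,s)\notin\Delta$, and that $T_{a,s}/T'_{a,s}$ is uniformly bounded for $(a,s)\in\Delta$. Then $T_{a,s}\le T'_{a,s}$ for all $(a,s)$.
\end{lemma}

\begin{proof}
Let $m_k\ge0$ be the least number such that $T_{a,s}\le e^{m_k}T'_{a,s}$ whenever $a+s=k$. Then $m_1=0$, and the sequence is bounded. Each of the two products in \eqref{eqn:tba} has one factor with index sum $k+1$ and one with index sum $k-1$. Hence $m_k\le\frac12(m_{k-1}+m_{k+1})$ for $k\ge2$. A nonnegative convex sequence which starts at $0$ and is $o(k)$ is identically zero.
\end{proof}

\section{Yangian modules}
\label{sec:yangian}

In this section $V=\CC^N$, and $P$ is the flip on $V\otimes V$. A finite dimensional module for the Yangian of $\gl_N$ is given by a space $M$ and a function $L(z)\in\End(V\otimes M)$, with $L(\infty)=1$, such that
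\begin{equation}
\label{eqn:RLL}
 (z-w+iP_{12})\,L_1(z)L_2(w)=L_2(w)L_1(z)\,(z-w+iP_{12})\,.
\end{equation}
Subscripts indicate the copy of $V$. In the notation of \cite{Molev}, $L(z)=\sum_{k,l}E_{lk}\otimes t_{kl}(z/i)$. All our functions $L$ will be rational. The tensor product of two modules is defined by multiplying their functions $L$. Equation \eqref{eqn:RLL} is preserved if $L$ is multiplied by a scalar function.

The next lemma moves an impurity from one end of the chain to the other. The local relation in its proof is due to Sutherland \cite{Su70}.

\begin{lemma}
\label{lem:transport}
Suppose $L(z)$ satisfies \eqref{eqn:RLL} and is regular and invertible at $z=0$. Write $L_j=L_j(0)$ and $\dot L_j=\frac{d}{dz}L_j(0)$. On $V^{\otimes n}\otimes M$ we have
\[
 \big(H_n+i\dot L_1L_1^{-1}\big)\,L_1\dotsm L_n=L_1\dotsm L_n\,\big(H_n+iL_n^{-1}\dot L_n\big)\,.
\]
\end{lemma}

\begin{proof}
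Put $w=0$ in \eqref{eqn:RLL}, differentiate at $z=0$, and multiply on the left by $P_{12}$. This gives
\[
 [P_{12},L_1L_2]=i(L_1\dot L_2-\dot L_1L_2)\,.
\]
Apply this to each pair $j,j+1$. The sum telescopes to
\[
 [H_n,L_1\dotsm L_n]=i\big(L_1\dotsm L_{n-1}\dot L_n-\dot L_1L_2\dotsm L_n\big)\,.\qedhere
\]
\end{proof}

Let $V_{a,s}$ be the irreducible $\gl_N$-module with highest weight $(s^a)$. Let $\calP=\sum E_{lk}\otimes e_{kl}\in\End(V\otimes V_{a,s})$, where the $e_{kl}$ are the standard generators of $\gl_N$. The \defn{evaluation module} $V_{a,s}(u)$ is this space with
\[
 L(z)=1+\frac{i\,\calP}{z+u-\frac i2(s-a)}\,.
\]
It is the trivial module if $as=0$. The following fact is the \defn{$T$-system} (see \cite{BaR,KNS}). We recall its derivation in order to fix the shifts.

\begin{proposition}
\label{prop:Tsystem}
Let $a,s\ge1$ and $N>a$. In the Grothendieck ring of Yangian modules,
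\[
 [V_{a,s}(u+\tfrac i2)][V_{a,s}(u-\tfrac i2)]=[V_{a,s+1}(u)][V_{a,s-1}(u)]+[V_{a+1,s}(u)][V_{a-1,s}(u)]\,.
\]
\end{proposition}

\begin{proof}
The Gelfand--Tsetlin character is an injective ring homomorphism on the Grothendieck ring. For the module of highest weight $\lambda$ with $L=1+i\calP/(z+iw)$, it equals
\[
 \sum_{\mathsf t}\prod_{\alpha\in\lambda}X_{\mathsf t(\alpha),\,w+c(\alpha)}
\]
\cite[\S8.5]{Molev}. The sum is over semistandard tableaux with entries at most $N$, the number $c(\alpha)$ is the content of the box $\alpha$, and the $X_{k,w}$ are commuting variables.

Let $\mathsf h_r(w)$ denote this sum for a single row of length $r$. By the Lindstr\"om--Gessel--Viennot lemma, the sum for $\lambda$ is $\det\big(\mathsf h_{\lambda_k-k+l}(w-l+1)\big)_{k,l}$. For $V_{a,s}(u)$, the numbers $w+c(\alpha)$ are centred at $u/i$. The assertion is now the Desnanot--Jacobi identity for the determinant of size $a+1$ representing $V_{a+1,s}(u)$.
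\end{proof}

\section{Proof of the main identity}
\label{sec:main}

We begin with two observations about an impurity $I=(a,s,u)$. First, $\epsilon_B$ is the central idempotent of $(s^a)$ divided by $\dim M^{(s^a)}$, so $\chi(\epsilon_B)=Q_{a,s}$. Second, $\sum_{b\in B}(j\ b)$ is a Jucys--Murphy element. Its eigenvalues on the image of $\epsilon_B$ are contents of boxes which can be added to the rectangle, so
\begin{equation}
\label{eqn:eigen}
 \textstyle\sum_{b\in B}(j\ b)\ \text{ has eigenvalues in $\{s,-a\}$ on the image of $\epsilon_B$}\,.
\end{equation}
This also holds when $B$ is empty.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The difference of the two sides is $\chi(X)$, for an element $X\in\CC[\symgp_{n+2as}]$ which does not depend on $\chi$. Fix $N\ge n+2as$. The Schur polynomials of degree $n+2as$ in $N$ variables are linearly independent. So it suffices to prove the identity when $\chi$ is the trace against the tensor power of a positive diagonal matrix $g$ on $V=\CC^N$.

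By Schur--Weyl duality, the effect of $\epsilon_B$ in this trace is to replace $V^{\otimes B}$ by $V_{a,s}$. The element $\sum_b(j\ b)$ acts as $\calP$ on the $j$th copy of $V$ and on $V_{a,s}$. We renormalize the function $L$ of $V_{a,s}(u)$ by putting
\[
 L^I(z)=\varphi_{a,s}(z+u)\,L(z)\,,\qquad\varphi_{a,s}(\zeta)=\frac{\zeta-\frac i2(s-a)}{\zeta+\frac i2(a+s)}\,.
\]
By \eqref{eqn:eigen}, $L^I(z)$ acts as $1$ where $\calP=s$, and as
\[
 \frac{z+u-\frac i2(a+s)}{z+u+\frac i2(a+s)}
\]
where $\calP=-a$. It is therefore regular and invertible at $z=0$, and at that point
\[
 i\dot L^I_j(L^I_j)^{-1}=i(L^I_j)^{-1}\dot L^I_j=K_j(I)\,.
\]

Take two impurities $I$ and $I'$, and let $G=L_1^I\dotsm L_n^I$, evaluated at $z=0$. The first $n-1$ factors of $G$ commute with $K_n(I')$. By Lemma~\ref{lem:transport},
\begin{align*}
 G^{-1}\big(H_n+K_1(I)+K_n(I')\big)G&=H_n+K_n(I)+(L_n^I)^{-1}K_n(I')L_n^I\\
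 &=H_n+iR_n(0)^{-1}\dot R_n(0)\,,
\end{align*}
where $R(z)=L^{I'}(z)L^I(z)$. Also $G$ commutes with the diagonal action of $g$. Therefore
\begin{equation}
\label{eqn:oneend}
 Z_n(I;I')=\tr_{V^{\otimes n}\otimes M}\Big(g\,\exp\big(-\beta(H_n+iR_n(0)^{-1}\dot R_n(0))\big)\Big)\,,
\end{equation}
where $M=V_{a',s'}(u')\otimes V_{a,s}(u)$.

The function $R$ is the function $L$ of the Yangian module $M$, multiplied by a scalar. This scalar is the same for the three pairs of impurities in the theorem, because
\[
 \varphi_{a,s}(\zeta+\tfrac i2)\varphi_{a,s}(\zeta-\tfrac i2)=\varphi_{a,s+1}(\zeta)\varphi_{a,s-1}(\zeta)=\varphi_{a+1,s}(\zeta)\varphi_{a-1,s}(\zeta)\,.
\]
If $M_0\subseteq M$ is a Yangian submodule, then $V^{\otimes n}\otimes M_0$ is invariant under $H_n$, $R_n(0)^{\pm1}$ and $\dot R_n(0)$. It is invariant under $g$ as well, since the Yangian contains $\gl_N$. So the right side of \eqref{eqn:oneend} is a sum over the composition factors of $M$, and the identity follows from Proposition~\ref{prop:Tsystem}.
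\end{proof}

\begin{example}
Take $a=s=1$, and consider the coefficient of $-\beta$. On the left side it is
\[
 \chi(H_n)+\frac{p_2-1}{(u+\frac i2)^2+1}+\frac{p_2-1}{(u-\frac i2)^2+1}=\chi(H_n)+\frac{p_2-1}2\,(A_1+A_3)\,.
\]
On the right side, the two elements $\epsilon_B$ on two letters add up to $1$, and have traces $\frac12(1\pm p_2)$. The coefficient is
\[
 \chi(H_n)+\frac{2p_2-(1+p_2)-\frac12(1-p_2)}3\,A_3-\frac{1-p_2}2\,A_1\,,
\]
which is the same.
\end{example}

\section{Factorization}
\label{sec:factorization}

In this section $\chi$ is of finite type, and we work in the representation of Section~\ref{sec:thoma}. Let $\rho_n(X)=\tr(g^{\otimes n}e^{-\beta H_n}X)/Z_n$ be the Gibbs state.

We use two standard facts about quantum spin systems. First, a spin chain on a half-line with a bounded nearest neighbour interaction has exactly one KMS state at each temperature (\cite{Araki75}; see \cite[Theorem 6.2.47]{BrR}). Second, if a sequence of dynamics converges strongly, then every weak limit point of their KMS states is a KMS state for the limiting dynamics \cite[Proposition 5.3.25]{BrR}.

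\begin{lemma}
\label{lem:ends}
There are states $\rho$ and $\rho'$ on half-infinite chains, depending weakly continuously on $\beta\in\RR$, with the following property. If $X$ acts on the first $m$ sites and $X'$ on the last $m$ sites, then $\rho_n(XX')\to\rho(X)\rho'(X')$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Absorb $\beta$ and $\log g$ into the interaction, so that all KMS states are taken at inverse temperature $1$. Fold the chain at its midpoint, and regard it as part of two parallel half-lines. Extend $\rho_n$ by the normalized trace on the unused sites.

The bond joining the two halves recedes to infinity, so the dynamics converge strongly to those of two uncoupled half-lines. Every limit point of $\rho_n$ is therefore a KMS state of this system. The system is itself a spin chain on a half-line, with site space $V\otimes V$. So its only KMS state is $\rho\otimes\rho'$, the product of the KMS states of the two half-lines.

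The same two facts, applied to a convergent sequence of values of $\beta$, give the continuity.
\end{proof}

\begin{proposition}
\label{prop:factor}
There are continuous functions $F_{a,s}(\beta,\kappa)$ on $\RR\times\CC$, entire in $\kappa$, with $F_{a,s}(0,\kappa)=F_{a,s}(\beta,0)=Q_{a,s}$, such that the functions
\[
 T_{a,s}(u)=F_{a,s}\Big(\beta,\frac1{u^2+(a+s)^2/4}\Big)
\]
satisfy
\[
 \lim_{n\to\infty}\frac{Z_n(a,s,u\,;\,a',s',u')}{Z_n}=T_{a,s}(u)\,T_{a',s'}(u')
\]
for all pairs of impurities. For real $u$,
\begin{equation}
\label{eqn:bound}
 e^{-|\beta|A_{a+s}(u)}\,Q_{a,s}\le T_{a,s}(u)\le e^{|\beta|A_{a+s}(u)}\,Q_{a,s}\,.
\end{equation}
Moreover $T_{a,0}=1$, $T_{0,s}=e^{\beta A_s}$, and $\phi=\log T_{1,1}(0)$.
\end{proposition}

\begin{proof}
Order the letters as $B,1,\dots,n,B'$. Then $K=\kappa\big(\sum_{b\in B}(1\ b)-s\big)$ acts only on $B$ and site $1$. The corresponding operator $K'$ acts only on site $n$ and $B'$.

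We first show that $K^{(n)}(t)=e^{-t\beta H_n}Ke^{t\beta H_n}$ stays near the left end, following Araki \cite{Araki69}. Write $h_j=(j\ \,j{+}1)-1$. The commutator $[h_{j_k},\dots[h_{j_1},K]\dots]$ has norm at most $4^k\|K\|$. It vanishes unless $j_1=1$ and $j_r\le1+\max(j_1,\dots,j_{r-1})$ for all $r>1$. The number of such sequences is the Bell number $\mathsf b_k$, and $\sum\mathsf b_kz^k/k!=e^{e^z-1}$ is entire. For $k<m$, these commutators involve only terms of $H_m$. Hence for $0\le t\le1$, the norms of the $K^{(n)}(t)$ are bounded independently of $n$, and for $n\ge m$,
\begin{equation}
\label{eqn:local}
 \|K^{(n)}(t)-K^{(m)}(t)\|\le2\|K\|\sum_{k\ge m}\frac{\mathsf b_k\,(4|\beta|)^k}{k!}\,.
\end{equation}
The same holds for $K'$ at the right end.

The operator $E(t)=e^{-t\beta(H_n+K+K')}e^{t\beta H_n}$ solves
\[
 \tfrac d{dt}E=-\beta E\,\big(K^{(n)}(t)+K'^{(n)}(t)\big)\,,\qquad E(0)=1\,.
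\]
Let $n\ge2m$, and replace the two coefficients by their approximations using the first $m$ and the last $m$ sites. These approximations have disjoint supports, so the solution at $t=1$ becomes $E_mE_m'$. Here $E_m=e^{-\beta(H_m+K)}e^{\beta H_m}$, and $E'_m$ is its analogue at the right end. By \eqref{eqn:local} and Gronwall's inequality, $\|E(1)-E_mE'_m\|\to0$ as $m\to\infty$, uniformly in $n\ge2m$. For the same reason $E_m$ converges in norm, locally uniformly in $(\beta,\kappa)$, and so does $E_m'$.

Let $\chi_B$ be the state $\tr(g^{\otimes B}\,\cdot\,)$. Then
\[
 Z_n(I;I')/Z_n=(\chi_B\otimes\rho_n\otimes\chi_{B'})\big(\epsilon_B\epsilon_{B'}E(1)\big)\,.
\]
Let $n\to\infty$ using Lemma~\ref{lem:ends}, and then let $m\to\infty$. The limit is the product of
\[
 F_{a,s}(\beta,\kappa)=\lim_{m\to\infty}(\chi_B\otimes\rho)(\epsilon_BE_m)
\]
and a similar factor for the right end. This function is continuous in $(\beta,\kappa)$ and entire in $\kappa$, as a locally uniform limit of such functions. It equals $\chi(\epsilon_B)=Q_{a,s}$ when $\beta\kappa=0$.

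Let $O=(1,0,0)$ be the empty impurity. Reversing the letters $1,\dots,n$ shows that $Z_n(I;O)=Z_n(O;I)$. So the two ends give the same function.

For real $u$, the element $K_1(I)$ is self-adjoint. By \eqref{eqn:eigen}, its norm on the image of $\epsilon_B$ is at most $A_{a+s}(u)$. The elements $H_n$ and $K_1(I)$ commute with $\epsilon_B$, and $X\mapsto\chi(\epsilon_BX)$ is a positive trace on the commutant of $\epsilon_B$. Since $\chi(\epsilon_Be^{-\beta H_n})=Q_{a,s}Z_n$, inequality \eqref{eqn:trace} gives \eqref{eqn:bound}. If $Q_{a,s}=0$, this trace is zero and \eqref{eqn:bound} still holds.

If $s=0$ then $K_1(I)=0$, and if $a=0$ then $K_1(I)=-A_s(u)$. This gives the boundary values. Finally, the impurity $(1,1,0)$ is just one more site of the chain. Hence $T_{1,1}(0)=\lim Z_{n+1}/Z_n=e^\phi$.
\end{proof}

\section{Zeros}
\label{sec:zeros}

Let $\chi$ still be of finite type. Dividing Theorem~\ref{thm:main} by $Z_n$ and applying Proposition~\ref{prop:factor}, we obtain
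\begin{equation}
\label{eqn:hirota}
 T_{a,s}(u+\tfrac i2)\,T_{a,s}(u-\tfrac i2)=T_{a,s+1}(u)T_{a,s-1}(u)+T_{a+1,s}(u)T_{a-1,s}(u)
\end{equation}
for $a,s\ge1$ and $u\in\RR$. Since $a+s\ge2$, the function $T_{a,s}$ is holomorphic for $|\operatorname{Im}u|<1$.

\begin{lemma}
\label{lem:zerofree}
If $(a,s)\in D$, then $T_{a,s}$ has no zeros in the strip $|\operatorname{Im}u|\le\frac12$, and $\log|T_{a,s}|$ is bounded there.
\end{lemma}

\begin{proof}
We have $A_k\le4$ for all $k\ge1$. By \eqref{eqn:bound} and \eqref{eqn:Q}, the right side of \eqref{eqn:hirota} is at least $e^{-8|\beta|}Q_{a,s}^2>0$. So for every real $\beta$, there are no zeros on the boundary of the strip.

As $|\operatorname{Re}u|\to\infty$ in the strip, $T_{a,s}(u)$ tends to $F_{a,s}(\beta,0)=Q_{a,s}$, uniformly for $\beta$ in a compact interval. For $\beta$ in such an interval, all zeros in the strip therefore lie in the interior of one fixed rectangle. By the argument principle, their number is continuous in $\beta$, and hence constant. At $\beta=0$ we have $T_{a,s}=Q_{a,s}$, so the number is zero. The limit at infinity also gives the boundedness.
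\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tba}]
Uniqueness follows from Lemma~\ref{lem:comparison}, with $\Delta=D$.

Suppose $\chi$ is of finite type. A bounded harmonic function $f$ on the strip, continuous up to the boundary, satisfies Poisson's formula
\[
 f(u)=\int_\RR\varsigma(u-v)\big(f(v+\tfrac i2)+f(v-\tfrac i2)\big)\,dv\qquad(u\in\RR)\,.
\]
By Lemma~\ref{lem:zerofree} we may take $f=\log|T_{a,s}|$. Then \eqref{eqn:hirota} gives \eqref{eqn:tba}. The other assertions are in Proposition~\ref{prop:factor}.

In general, let $\chi^{(m)}\to\chi$ with each $\chi^{(m)}$ of finite type, so that $Q^{(m)}_{a,s}\to Q_{a,s}$. By \eqref{eqn:bound}, $T^{(m)}_{a,s}$ lies between $e^{\pm4|\beta|}Q^{(m)}_{a,s}$. In particular it tends to $0$ if $Q_{a,s}=0$.

For $(a,s)\in D$ and large $m$, the logarithm on the right side of \eqref{eqn:tba} is bounded independently of $m$, by \eqref{eqn:Q}. Since $\varsigma'$ is integrable, the functions $\log T^{(m)}_{a,s}$ are uniformly Lipschitz. Pass to a subsequence along which they all converge locally uniformly. By dominated convergence, the limit satisfies \eqref{eqn:tba}, and it obeys the required bound. Finally $\phi^{(m)}\to\phi$ by \eqref{eqn:rate}, so $\phi=\log T_{1,1}(0)$.
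\end{proof}

\begin{remark}
\label{rmk:scale}
Multiplying each $T_{a,s}$ and $Q_{a,s}$ by $r^{as}$, for some $r>0$, preserves \eqref{eqn:tba} and the boundary values, and adds $\log r$ to $\log T_{1,1}(0)$. So for the $\gl_N$ chain we may use any positive diagonal $g$, whatever its trace.

For this chain we also have $T_{N,s}=Q_{N,s}=(\det g)^s$. Indeed, the eigenvalue $-N$ in \eqref{eqn:eigen} would require a partition with $N+1$ rows, so $K_1(N,s,u)$ acts as zero on the image of $\epsilon_B$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:GT}]
By Remark~\ref{rmk:scale} we have $T_{2,s}=1$. Put $\eta_s=T_{1,s+1}T_{1,s-1}e^{-\beta A_s}$ for $s\ge1$. Then \eqref{eqn:tba} reads
\[
 \log T_{1,s}=\varsigma*\big(\beta A_s+\log(1+\eta_s)\big)\,.
\]
By \eqref{eqn:fourier}, we have $\varsigma*(A_{s-1}+A_{s+1})=A_s$ for $s\ge2$, and $\varsigma*A_2=A_1-2\pi\varsigma$. Substituting into the definition of $\eta_s$ gives the stated equations. The limit of $\frac1s\log\eta_s$ follows from $\frac1s\log Q_{1,s}\to\theta$. The formula for the pressure follows from $(\varsigma*A_1)(0)=2\log2$.

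If $\eta'$ is another solution, let $m_s=\sup_u|\log(\eta_s/\eta_s')|$ for $s\ge1$, and let $m_0=0$. This sequence is convex and $o(s)$, so it vanishes.
\end{proof}

We can now isolate a single irreducible module.

\begin{corollary}
\label{cor:irreducible}
Let $\lambda(n)\vdash n$ have at most $N$ parts, and suppose $\lambda(n)/n\to\nu$, with $\nu_N>0$. For $\xi\in\RR^N$, let $\Phi(\xi)=\log T_{1,1}(0)$ be computed from \eqref{eqn:tba} with $g=\diag(e^{\xi_1},\dots,e^{\xi_N})$. Then
\[
 \lim_{n\to\infty}\tfrac1n\log\chi^{\lambda(n)}(e^{-\beta H_n})=\min_\xi\big(\Phi(\xi)-\nu\cdot\xi\big)\,.
\]
\end{corollary}

\begin{proof}
Write $z_\lambda=\chi^\lambda(e^{-\beta H_n})$. By Theorem~\ref{thm:tba},
\[
 \Phi(\xi)=\lim_{n\to\infty}\tfrac1n\log\sum_{\lambda\vdash n}\schur_\lambda(e^\xi)\,z_\lambda\,.
\]
This function is convex and symmetric, and lies within $2|\beta|$ of $\log\sum e^{\xi_j}$. It is differentiable, since the pressure of a one-dimensional chain is analytic in the interaction \cite{Araki69}. So the minimum $C$ is attained at a point $\xi$ with $\xi_1\ge\dots\ge\xi_N$, and $\nabla\Phi(\xi)=\nu$.

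We have $\schur_\lambda(e^{\xi'})\ge e^{\lambda\cdot\xi'}$ for all $\xi'$. Taking $\xi'=\xi$ shows that the upper limit is at most $C$.

At the decreasing point $\xi$, the reverse inequality holds up to a factor polynomial in $n$. There are also only polynomially many $\lambda$. So there are partitions $\mu(n)\vdash n$ with $\frac1n(\mu(n)\cdot\xi+\log z_{\mu(n)})\to\Phi(\xi)$. By the inequality for general $\xi'$, every limit point of $\mu(n)/n$ is a subgradient of $\Phi$ at $\xi$. Hence $\mu(n)/n\to\nu$ and $\frac1n\log z_{\mu(n)}\to C$.

Let $0<\delta<1$ and $m=\lfloor(1-\delta)n\rfloor$. For large $n$ we have $\mu(m)\subseteq\lambda(n)$, so $M^{\mu(m)}$ occurs in the restriction of $M^{\lambda(n)}$. By \eqref{eqn:trace}, $z_{\lambda(n)}\ge e^{-2|\beta|(n-m)}z_{\mu(m)}$. Letting $n\to\infty$ and then $\delta\to0$ gives the lower bound.
\end{proof}

\section{Low temperature}
\label{sec:low}

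In this section we prove Theorem~\ref{thm:low}. Take $g=1$ on $\CC^N$, as in Remark~\ref{rmk:scale}, and let $\beta>0$. By Weyl's formula, $Q_{a,s}=\dim V_{a,s}$ is a polynomial in $s$ of degree $a(N-a)$. Let $\Delta=\{(a,s)\mid1\le a<N,\ s\ge1\}$.

We first remove the part of $\log T_{a,s}$ which is linear in $\beta$. For $0\le a\le N$ and $s\ge0$, not both zero, define $t_{a,s}$ by
\[
 \widehat t_{a,s}(k)=2\pi e^{-s|k|/2}\,\frac{\sinh((N-a)k/2)}{\sinh(Nk/2)}\,.
\]
Then $t_{0,s}=A_s$ and $t_{N,s}=0$, and $|t_{a,s}|\le4/s$ for $s\ge1$. Fourier inversion gives
\begin{equation}
\label{eqn:t}
 t_{1,1}(0)=e_N\,,\qquad t_{a,0}(u)=\frac{2\pi}N\cdot\frac{\sin(\pi a/N)}{\cosh(2\pi u/N)-\cos(\pi a/N)}\quad(1\le a<N)\,.
\end{equation}
For $(a,s)\in\Delta$, we have $t_{a,s+1}+t_{a,s-1}=t_{a+1,s}+t_{a-1,s}$, and the convolution of either side with $\varsigma$ is $t_{a,s}$. Hence
\[
 U_{a,s}=T_{a,s}\,e^{-\beta t_{a,s}}
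\]
again satisfies \eqref{eqn:tba} on $\Delta$.

Let $b=(b_1,\dots,b_{N-1})$ be continuous functions $\RR\to[0,1]$. A \defn{solution with data $b$} is a family of positive continuous functions $U_{a,s}$ satisfying \eqref{eqn:tba} on $\Delta$, with $\log(U_{a,s}/Q_{a,s})$ uniformly bounded there, and with boundary values
\[
 U_{0,s}=U_{N,s}=1\,,\qquad U_{a,0}=b_a\,.
\]
The family constructed above is a solution with data $b_a=e^{-\beta t_{a,0}}$.

\begin{lemma}
\label{lem:data}
A solution with data $b$ is unique, is nondecreasing as a function of $b$, and satisfies
\[
 Q_{a,s-1}\le U_{a,s}\le Q_{a,s}\qquad\text{on $\Delta$}\,.
\]
If a sequence of data which admit solutions converges pointwise to continuous data $b$, then the solutions converge pointwise to a solution with data $b$.
\end{lemma}

\begin{proof}
By \eqref{eqn:Q}, the constants $Q_{a,s}$ are a solution with data $1$, and the constants $Q_{a,s-1}$ are a solution with data $0$. The first assertion now follows from Lemma~\ref{lem:comparison}.

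For the second, the bounds just proved make each $\log U_{a,s}$ uniformly Lipschitz along the sequence. Every subsequential limit is a solution with data $b$, by dominated convergence. Uniqueness then gives convergence.
\end{proof}

The pressure is $\beta e_N+\log U_{1,1}(0)$, and Lemma~\ref{lem:data} gives $1\le U_{1,1}\le N$. If $E_n$ is the least eigenvalue of $H_n$, then
\[
 e^{-\beta E_n}\le\tr e^{-\beta H_n}\le N^ne^{-\beta E_n}\,.
\]
Letting $n\to\infty$ and then $\beta\to\infty$, we obtain $E_n/n\to-e_N$. It remains to show that $\beta\log U_{1,1}(0)\to N(N-1)/12$.

For any solution with positive data, put
\[
 \ell_{a,s}=\log U_{a,s}\,,\qquad Y_{a,s}=\frac{U_{a,s+1}U_{a,s-1}}{U_{a+1,s}U_{a-1,s}}\,,\qquad f_{a,s}=\log(1+Y_{a,s})\,.
\]
We write $\ell_s$, $Y_s$, $f_s$ for the vectors with components $a=1,\dots,N-1$. Let $\mathsf C$ be the adjacency matrix of the path on these indices. For $s\ge1$, the equations take the form
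\begin{equation}
\label{eqn:vector}
 \ell_s=\varsigma*(f_s+\mathsf C\ell_s)\,,\qquad\log Y_s=\ell_{s+1}+\ell_{s-1}-\mathsf C\ell_s\,.
\end{equation}

Since $\|\mathsf C\|<2$, the first equation can be solved for $\ell_s$ by a Neumann series. The resulting kernel has Fourier transform $(2\cosh(k/2)-\mathsf C)^{-1}$, whose first row has entries $\widehat t_{a,0}/2\pi$. Our functions $U_{a,s}$ are even, so
\begin{equation}
\label{eqn:excess}
 \beta\log U_{1,1}(0)=\frac1\pi\sum_{a=1}^{N-1}\int_0^\infty\beta\,t_{a,0}(u)f_{a,1}(u)\,du\,.
\end{equation}

Substitute $u=v+\frac N{2\pi}\log\beta$, and put $w=e^{-2\pi v/N}$. By \eqref{eqn:t}, as $\beta\to\infty$,
\[
 \beta t_{a,0}(u)\to\mu_aw\,,\qquad\text{where }\mu_a=\tfrac{4\pi}N\sin\tfrac{\pi a}N\,.
\]
By Lemma~\ref{lem:data}, the translated solutions converge to the solution $U^\infty$ with data $b_a=e^{-\mu_aw}$.

For $u\ge0$, the quantity $\beta t_{a,0}(u)$ lies between two fixed positive multiples of $w$. Also $0\le f_{a,1}\le Q_{a,2}\,e^{-\beta t_{a,0}}$, by Lemma~\ref{lem:data}. So the integrands in \eqref{eqn:excess} are dominated by a function of the form $c_1we^{-c_2w}$, which is integrable in $v$. Therefore
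\[
 \lim_{\beta\to\infty}\beta\log U_{1,1}(0)=\frac{J}\pi\,,\qquad\text{where }J=\sum_{a=1}^{N-1}\int_\RR\mu_aw\,f^\infty_{a,1}(v)\,dv\,.
\]
The following lemma completes the proof of Theorem~\ref{thm:low}. It is the dilogarithm computation familiar from the physics literature \cite{Babujian,KlP}, with the necessary estimates supplied by Lemma~\ref{lem:data}.

\begin{lemma}
$J=\pi N(N-1)/12$.
\end{lemma}

\begin{proof}
We drop the superscript $\infty$. The data increase from $0$ to $1$ as $v$ runs over $\RR$. Applying Lemma~\ref{lem:data} to translates, we see that $U_{a,s}$ is nondecreasing in $v$, with limits $Q_{a,s-1}$ at $-\infty$ and $Q_{a,s}$ at $+\infty$. Consequently
\begin{equation}
\label{eqn:shift}
 Y_{a,1}(-\infty)=0\,,\qquad Y_{a,s+1}(-\infty)=Y_{a,s}(+\infty)\,.
\end{equation}
Counting degrees in $s$ shows that $Y_{a,s}(+\infty)\to\infty$ as $s\to\infty$.

For $s\ge1$ put $\Lambda_s=f_s+\mathsf C\ell_s$. Its components are the logarithms on the right side of \eqref{eqn:tba}, so they are also nondecreasing. Thus $\ell_s$, $\Lambda_s$ and $f_s$ are smooth, bounded and of bounded variation. As $s\to\infty$, their sup norms are $O(\log s)$ and their total variations are $O(1/s)$.

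On vector valued functions of this kind, consider the antisymmetric form
\[
 \langle f,\tilde f\rangle=\sum_a\int_\RR\big(f_a\,d\tilde f_a-\tilde f_a\,df_a\big)\,.
\]
The operators $\mathsf C$ and $\mathsf S=\varsigma*$ commute, and each can be moved from one argument to the other. For $\mathsf S$ this is Fubini's theorem, since $\varsigma$ is even. By \eqref{eqn:vector} we have $\ell_s=\mathsf S\Lambda_s$ and $f_s=(1-\mathsf C\mathsf S)\Lambda_s$. Hence for $s\ge1$,
\[
 \langle f_s,\mathsf C\ell_s\rangle=0\,,\qquad\langle f_s,\ell_{s+1}\rangle+\langle f_{s+1},\ell_s\rangle=0\,.
\]
The second equation in \eqref{eqn:vector} now gives
\begin{equation}
\label{eqn:telescope}
 \sum_{s=1}^r\langle f_s,\log Y_s\rangle=\langle f_1,\ell_0\rangle+\langle f_r,\ell_{r+1}\rangle\,.
\end{equation}

The function $\ell_{a,0}=-\mu_aw$ is unbounded at $-\infty$. However, $f_{a,1}$ and its derivative are $O(we^{-\mu_aw})$ there. So the integrals involving $\ell_0$ converge, and integration by parts gives
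\[
 \langle f_1,\ell_0\rangle=2\sum_a\int_\RR f_{a,1}\,d\ell_{a,0}=\frac{4\pi}N\,J\,.
\]
The last term of \eqref{eqn:telescope} is $O(r^{-1}\log r)$.

To evaluate the left side, let
\[
 \calL(Y)=\int_0^Y\Big(\frac{\log(1+z)}z-\frac{\log z}{1+z}\Big)\,dz\,,
\]
so that $\calL(\infty)=\pi^2/3$. Then
\[
 \langle f_s,\log Y_s\rangle=\sum_a\big(\calL(Y_{a,s}(+\infty))-\calL(Y_{a,s}(-\infty))\big)\,.
\]
By \eqref{eqn:shift}, the left side of \eqref{eqn:telescope} equals $\sum_a\calL(Y_{a,r}(+\infty))$, which tends to $(N-1)\pi^2/3$ as $r\to\infty$. Hence $\frac{4\pi}NJ=(N-1)\pi^2/3$.
\end{proof}

\begin{remark}
For fixed $u$, the data $e^{-\beta t_{a,0}(u)}$ tend to $0$ as $\beta\to\infty$. So Lemma~\ref{lem:data} gives $U_{a,s}(u)\to Q_{a,s-1}$. Once the energy shift is removed, the impurity $V_{a,s}$ contributes only $\dim V_{a,s-1}$ states at low temperature. For $N=2$, this is the Kondo screening of a spin $s/2$ to a spin $(s-1)/2$.
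\end{remark}

\section{Discussion}
\label{sec:discussion}

Theorem~\ref{thm:tba} shows that the string hypothesis gives the correct free energy. It says nothing about the location of Bethe roots, or about the individual solutions of the discrete inverse Wronskian problem. A natural next step would be to replace $H_n$ by a real combination of the local charges in the Bethe subalgebra. This would address their joint distribution, and would require a version of Lemma~\ref{lem:transport} for each charge.

The proof of Lemma~\ref{lem:zerofree} needs only three things: impurities which are self-adjoint for real values of the spectral parameter, a bilinear relation with nonnegative terms on the right, and holomorphy in the relevant strip. We have not treated the XXZ chain, chains of higher spin or of other Lie types, or the Hubbard model. It would be interesting to know for which of these the three conditions can be met.

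Finally, when the rectangle is a single row or column, $|B|!\,\epsilon_B$ is one of the elements $\alpha_B^\pm$ from which Purbhoo builds his identity \cite{Purbhoo}. For general shapes, the same character sums make up the universal Pl\"ucker coordinates of \cite{KP}. Theorem~\ref{thm:main} has the form of a three-term Pl\"ucker relation, but our proof passes through Schur--Weyl duality. A proof by cancellation of permutations, in the manner of \cite{Purbhoo}, might explain how the Gaudin and XXX identities are related.

\end{document}
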